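\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Hy{{\mathbb H}}
\def\E{{\mathbf E}}
\def\sys{\operatorname{sys}}
\def\qed{\hfill$\square$\bigskip}
\def\pf{{\noindent{\bf Proof \hspace{2mm}}}}

\begin{document}

\title{Non-orderable hyperbolic manifolds\\ of large injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed hyperbolic manifolds of arbitrarily large injectivity
radius whose fundamental groups are not left-orderable. The groups are
virtually bi-orderable, but the least index of a left-orderable subgroup can
be made as large as we please. For given bounds on the radius and the index,
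examples exist in all sufficiently large dimensions. The proof produces
negatively curved $2$-complexes with no short essential loops whose groups
cannot act on the line, and embeds these groups in cocompact arithmetic
lattices. The corresponding question in a fixed dimension, and in particular
for $3$-manifolds, is not settled here.
\end{abstract}

\section{Introduction}

A group is {\it left-orderable} (LO) if it carries a total order preserved by
left multiplication, and {\it bi-orderable} if it carries one preserved by
multiplication on both sides. It has one of these properties {\it virtually}
if some subgroup of finite index does.

Boyer, Rolfsen and Wiest \cite{BRW} determined which Seifert and $Sol$
manifolds have orderable groups. They singled out hyperbolic geometry as the
difficult case, and asked whether hyperbolic $3$-manifold groups are at least
virtually orderable. Many of these groups fail to be LO \cite{RSS},
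\cite{CD}, but by Agol's theorem \cite{Ag} all of them are virtually
bi-orderable. By work of Haglund and Wise \cite{HW2}, so are the groups of
the closed standard arithmetic hyperbolic manifolds of every dimension.

These theorems do not say which covers are orderable. One might hope for a
geometric answer, namely that a hyperbolic manifold has an LO group as soon
as it has no short closed geodesics. For Bowditch's {\it diffuse} groups, a
class which contains the LO groups and shares their unique product property,
this is true: the group of a closed hyperbolic manifold of any dimension is
diffuse if the injectivity radius exceeds $\log(1+\sqrt2)$ \cite{Bow}.
Deroin, Navas and Rivas \cite[\S 1.4]{DNR} ask whether there are closed
hyperbolic $3$-manifolds with non-LO groups and injectivity radius tending to
infinity. Our main result answers this question when the dimension is allowed
to grow, and shows that no universal bound on the radius, or on the degree of
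a cover, accounts for virtual orderability.

\begin{thm}\label{main}
Given $R>0$ and $D\geqslant 1$, there is $n_0$ such that for every
$n\geqslant n_0$ there is a closed, connected, orientable hyperbolic
$n$-manifold $M$ with the following properties. \\
$(1)$ The injectivity radius of $M$ is greater than $R$ at every point. \\
$(2)$ No subgroup of index at most $D$ in $\pi_1(M)$ is left-orderable. \\
$(3)$ $\pi_1(M)$ is virtually bi-orderable. \\
Such an $M$ can be found in every commensurability class of standard
arithmetic $n$-manifolds defined over $K=\Q(\cos\frac{2\pi}{7})$.
\end{thm}

Irreducible lattices in semisimple groups of higher rank with finite centre
are never LO, by a theorem of Deroin and Hurtado \cite{DH}. In that setting
large injectivity radius is obtained simply by passing to covers. Part (3)
shows that we cannot argue in this way, since the obstruction has to
disappear in a finite cover. We also mention Dunfield's computer-assisted
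example of a hyperbolic $3$-manifold whose group is diffuse but not LO (see
the appendix to \cite{KR}).

Our obstruction is carried by a $2$-complex. For $k\geqslant 5$, a
{\it $k$-gonal complex} will mean a finite, connected $2$-dimensional complex
$X$ whose edges have {\it types} $i\in\Z/k$ and whose vertices have types
$\{i,i+1\}$, subject to three conditions. An edge of type $i$ joins vertices
of types $\{i-1,i\}$ and $\{i,i+1\}$. Each $2$-cell is a $k$-gon with one
side of each type. No two $2$-cells have two consecutive sides in common.
Cutting each $k$-gon into $k$ squares gives a square complex with one vertex
for each cell of $X$, and we write $\sys(X)$ for the least length of an
essential closed edge path in this square complex.

\begin{thm}\label{complex}
Given $L$ and $D$, there is a $k$-gonal complex $X$, for some
$k\equiv 1\pmod 6$, such that $\sys(X)>L$ and $\pi_1(X)$ is infinite, has no
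proper subgroup of index at most $D$, and has no non-trivial homomorphism to
$Homeo_+(\R)$.
\end{thm}

The complex is chosen at random in \S\ref{random}, and its actions are
studied in \S\ref{actions}. Orlef \cite{Or} showed that random groups are not
LO by finding, for each choice of signs of the generators, a relator which
contradicts it. A complex with large systole has many vertices, and every
height function on them gives a choice of signs which no relator contradicts.
The main point of our argument is to use a fixed point theorem to extract a
balanced choice of signs from a hypothetical action. In \S\ref{embed} and
\S\ref{closed} we pass from complexes to manifolds.

\begin{thm}\label{arith}
Let $X$ be a $k$-gonal complex with $k\equiv 1\pmod 3$. For all large $n$,
every commensurability class of standard arithmetic lattices over $K$ in
$Isom_+(\Hy^n)$ contains a lattice with a quasiconvex subgroup
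$\Delta\cong\pi_1(X)$, all of whose non-trivial elements have translation
length at least $\sys(X)/20$.
\end{thm}

\begin{prop}\label{cover}
Let $\Gamma_0\subset Isom_+(\Hy^n)$ be a cocompact standard arithmetic
lattice, and $\Delta$ a quasiconvex subgroup whose non-trivial elements have
translation length greater than $2R$. Then $\Delta$ lies in a finite index
subgroup of $\Gamma_0$ whose non-trivial elements have the same property.
\end{prop}

Convex cocompact actions of polygons of finite groups on real hyperbolic
spaces were constructed by Bourdon \cite{Bou} and Kapovich \cite{Ka}, and the
representation in \S\ref{embed} is of the same kind. What we need in addition
is that it be integral, and that its length estimate be independent of $X$.
The use of separability to enlarge a subgroup to a manifold group follows
Kolpakov, Reid and Slavich \cite{KRS}. \\

\noindent{\bf Proof of theorem \ref{main}} \hspace{2mm} Take $X$ from theorem
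\ref{complex} with $L\geqslant 40R$, embed its group $\Delta$ by theorem
\ref{arith}, and let $\Gamma\supset\Delta$ be given by proposition
\ref{cover}. Then $\Gamma$ is torsion-free and $M=\Hy^n/\Gamma$ satisfies
(1). A subgroup of index at most $D$ in $\Gamma$ meets $\Delta$ in a subgroup
of index at most $D$, and so contains $\Delta$. Since $\Delta$ is not LO, (2)
follows. Part (3) is contained in theorem \ref{special} below. \qed

The theorem falls short of what one would most like to know. Our $n_0$
depends on $R$ and $D$, and the method gives nothing in dimension three,
where orderability is conjecturally governed by Heegaard Floer homology
\cite{BGW}. We end the introduction with two questions.

\begin{ques}
{\rm Is there a fixed $n$ for which closed hyperbolic $n$-manifolds with
non-LO groups have unbounded injectivity radius?}
\end{ques}

\begin{ques}
{\rm Can $M$ be chosen so that $\pi_1(M)$ has no non-trivial LO quotient?}
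\end{ques}

\section{Ordered groups and special groups}\label{background}

A countable group is LO exactly when it embeds in $Homeo_+(\R)$. If a group
acts non-trivially on $\R$ by increasing homeomorphisms, then restricting to
an interval of moved points gives an action without a global fixed point (see
\cite{BRW} for both facts).

A quadratic space over a totally real field $F\subset\R$ is {\it admissible}
if it has signature $(n,1)$ and is positive definite at the other real
places. The stabilizer in $Isom_+(\Hy^n)$ of a lattice in such a space, over
the integers of $F$, is a {\it standard arithmetic lattice}. It is cocompact
if $F\ne\Q$. We call a group {\it special} if it is the fundamental group of
a compact special cube complex \cite{HW1}.

\begin{thm}\label{special} {\rm (Agol, Haglund--Wise)} \\
$(1)$ A hyperbolic group acting properly and cocompactly on a CAT$(0)$ cube
complex is virtually special {\rm\cite{Ag}}. So is a cocompact standard
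arithmetic lattice {\rm\cite{HW2}, \cite{BHW}}. \\
$(2)$ Quasiconvex subgroups of a virtually special hyperbolic group are
separable and virtually special. If the group is special, they are retracts
of finite index subgroups {\rm\cite{HW1}}. \\
$(3)$ A special group embeds in a right-angled Artin group {\rm\cite{HW1}},
and so is bi-orderable {\rm\cite{DT}}. \qed
\end{thm}

We write $\widehat\Gamma$ for the profinite completion of $\Gamma$.

\begin{thm}\label{profinite} {\rm (Minasyan \cite{Mi}, Schreve \cite{Sc})} \\
$(1)$ If $\Gamma$ is special, then elements of $\Gamma$ which are conjugate
in $\widehat\Gamma$ are conjugate in $\Gamma$, and the centralizer in
$\widehat\Gamma$ of an element of $\Gamma$ is the closure of its centralizer
in $\Gamma$. \\
$(2)$ A virtually special group is good in the sense of Serre. Hence, if it
has finite cohomological dimension, its profinite completion is torsion-free.
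\qed
\end{thm}

The vertex links of a $k$-gonal complex are simple bipartite graphs. Its
square subdivision is therefore non-positively curved, and the complex is
locally CAT$(-1)$ when its $2$-cells are made regular right-angled hyperbolic
polygons. Thus its group is torsion-free, hyperbolic and virtually special.

\section{Polygonal complexes and arithmetic lattices}\label{embed}

In this section we prove theorem \ref{arith}. Write $k=3r+4$, let $\cal O$ be
the ring of integers of $K$, put $\theta=2\pi/7$, and define $\epsilon>0$ by
$2\cosh\epsilon=1+2\cos\theta$. Then $\epsilon>0.49$. Two elements of $\Z/k$
are {\it distant} if they are neither equal nor consecutive.

\subsection{Graph products acting on hyperbolic space}

\begin{lemma}\label{polygon}
There are an admissible $3$-dimensional space over $K$, an $\cal O$-lattice
$\Lambda_0$ in it on which the inner product takes values in $\cal O$, unit
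vectors $n_i\in\Lambda_0$ $(i\in\Z/k)$ and a point $o\in\Hy^2$ such that
$(o,n_i)>0$, $(n_i,n_{i+1})=0$, and $(n_i,n_j)\leqslant-2\cosh\epsilon$
whenever $i,j$ are distant.
\end{lemma}

\pf The inward unit normals to two sides of the regular right-angled heptagon
which are $j$ steps apart have inner product
$$\frac{\cos j\theta-\cos\theta}{1-\cos\theta}
=1-|1+e^{i\theta}+\cdots+e^{i(j-1)\theta}|^2\in{\cal O}.$$
The Gram matrix has rank $3$. Its Galois conjugates are obtained by replacing
$\theta$ with $2\theta$ or $3\theta$, whose cosines are negative, so they are
positive semidefinite. Let $\Lambda_0$ be the $\cal O$-span of the seven
normals. It is invariant under the reflection group of the heptagon, and so
contains the unit normals of all lines of the associated tiling.

By the formula, the lines through non-adjacent sides of a tile are at least
$\cosh^{-1}(1+2\cos\theta)$ apart. The same then holds for any two disjoint
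lines of the tiling, since neither can enter the interior of the union of the
tiles bordering the other. Now take a chain of $r$ tiles, each intermediate
tile being glued to its neighbours along non-adjacent sides. This is a convex
right-angled polygon with $3r+4$ sides, and its non-adjacent sides lie on
disjoint lines. Let the $n_i$ be its inward normals and $o$ an interior
point. \qed

Let $G_i$ $(i\in\Z/k)$ be non-trivial finite groups, and let $G$ be their
graph product over the $k$-cycle: the quotient of their free product in which
$G_i$ commutes with $G_{i+1}$. For $g\in G$, let $|g|$ be the least number of
syllables, that is elements of $\bigcup G_i$, whose product is $g$. Suppose
that a finite group $Q$ acts by automorphisms on each $G_i$.

\begin{lemma}\label{rep}
The group $G\rtimes Q$ acts on an admissible space over $K$, preserving an
$\cal O$-lattice and the upper sheet of the hyperboloid, so that $Q$ fixes
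$o$ and $d(o,go)\geqslant\epsilon(|g|/2-1)$ for all $g\in G$.
\end{lemma}

\pf Enlarge $\Lambda_0$ to a lattice $\Lambda$ by adjoining orthonormal
vectors $e_{i,g}$ $(1\ne g\in G_i)$ orthogonal to $\Lambda_0$, and put
$e_{i,1}=n_i$. Let $g\in G_i$ send $e_{i,h}$ to $e_{i,gh}$ and fix the
orthogonal complement of these vectors. Thus
$$gx=x+\sum_{h\in G_i}(x,e_{i,h})(e_{i,gh}-e_{i,h}),$$
and $\Lambda$ is preserved. The groups $G_i$ and $G_{i+1}$ act on orthogonal
subspaces, so they commute. Let $Q$ fix $\Lambda_0$ and permute the $e_{i,g}$
through its action on $G_i$. This defines the action.

In the hyperbolic space $\Hy$ of $\Lambda$ consider the sets
$$C_i=\{x : (x,n_i)>(x,e_{i,g})\mbox{ for all }1\ne g\in G_i\},
\qquad Y_i=\Hy\setminus C_i.$$
Then $C_i$ contains $o$ and is invariant under $G_{i\pm1}$, while
$gC_i\subset Y_i$ for $1\ne g\in G_i$. The set $Y_i$ is a union of
half-spaces with unit normals $(e_{i,g}-n_i)/\sqrt2$. For distant $i,j$, two
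such normals have inner product $(n_i,n_j)/2\leqslant-\cosh\epsilon$, and
neither half-space contains $o$. Hence $d(Y_i,Y_j)\geqslant\epsilon$.

Write $g=g_1\cdots g_l$ with $l=|g|>0$ and $g_a\in G_{i(a)}$. Give the
indices the partial order generated by $a\prec b$ when $a<b$ and $i(a),i(b)$
are equal or distant. Each linear extension yields another shortest
expression for $g$. The set $Z_a=g_1\cdots g_{a-1}Y_{i(a)}$ does not depend
on which of these expressions is used, since $Y_i$ is invariant under
$G_{i\pm1}$. Antichains have at most two elements, so by Dilworth's theorem
there is a maximal chain with at least $l/2$ elements.

If $a\prec b$ are consecutive in this chain, we may assume that $b=a+1$. Then
$i(a)\ne i(b)$ by minimality of $l$, so these indices are distant. The open
$\epsilon$-neighbourhood of $Z_b$ therefore lies in
$g_1\cdots g_aC_{i(a)}\subset Z_a$. The first element of the chain can be
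moved to the front of the word, so its set does not contain $o$. The last can
be moved to the end, so its set contains $go$. The estimate follows. \qed

\subsection{From a complex to a graph product}

Let $\Delta=\pi_1(X)$ and let $\widetilde X$ be the universal cover of the
square subdivision of $X$. A vertex $x$ of $\widetilde X$ is a polygon, edge
or vertex of the original cell structure, and accordingly has a type $T(x)$
of the form $\emptyset$, $\{i\}$ or $\{i,i+1\}$. Along an edge the type gains
or loses one element $i$, which we call the {\it label} of the edge. Edges
dual to the same hyperplane have the same label. Distances between vertices
are measured in the $1$-skeleton, so a path is geodesic exactly when it
crosses no hyperplane twice.

A graph product $G$ as above acts on a similar CAT$(0)$ square complex $B$,
its right-angled building \cite{Da}. The vertices are the cosets $gG_T$,
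where $G_T=\prod_{i\in T}G_i$, and an edge labelled $i$ joins $gG_T$ to
$gG_{T\cup\{i\}}$. The coset $g\langle G_{i-1},G_{i+1}\rangle$ depends only
on the hyperplane dual to this edge. As $B$ is a CAT$(-1)$ union of regular
right-angled $k$-gons, its $1$-skeleton is $\delta$-hyperbolic for some
$\delta$ which depends only on $k$. Fix an integer $t>12\delta$.

There is a finite index normal subgroup $\Delta'\subset\Delta$ such that
distinct hyperplanes within distance $t$ of each other lie in distinct
$\Delta'$-orbits. Indeed, let $S$ be the stabilizer of one of finitely many
orbit representatives $h$. The elements moving $h$ to a different hyperplane
within distance $t$ form finitely many double cosets $S\gamma S$. Since $S$
is quasiconvex, hence separable, we can arrange that $\gamma\notin S\Delta'$
for each of them.

Let $G_i$ be the $\Z/2$-vector space, written multiplicatively, with basis
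the $\Delta'$-orbits $[h]$ of hyperplanes labelled $i$. The group
$Q=\Delta/\Delta'$ permutes this basis. Fix a vertex $x_0$ of type
$\emptyset$. As in \cite{HW1}, define $\psi(x)=[h_1]\cdots[h_l]\in G$, where
$h_1,\ldots,h_l$ are the hyperplanes crossed by a path from $x_0$ to $x$.
This is independent of the path, because crossing hyperplanes have
consecutive labels. Then $\gamma\mapsto(\psi(\gamma x_0),\gamma\Delta')$ is a
homomorphism $\Delta\to G\rtimes Q$, and $x\mapsto\psi(x)G_{T(x)}$ is a map
$\widetilde X\to B$ taking edges to edges with the same label.

\begin{lemma}\label{local}
This map takes geodesics of length at most $t$ to geodesics.
\end{lemma}

\pf Otherwise the image of such a geodesic crosses some hyperplane twice.
Choose two such crossings as close together as possible, with label $i$. The
image path between them is a geodesic with both ends on one side of the
carrier of the hyperplane. That side is convex, so all the intervening edges
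have label $i-1$ or $i+1$. Let $h\ne h'$ be the hyperplanes of $\widetilde X$
dual to the two edges labelled $i$.

Suppose that the types of the intervening vertices do not contain $i$. They
are then $\emptyset$, $\{i-1\}$ or $\{i+1\}$. A vertex of $\widetilde X$ of
such a type meets exactly one edge labelled $i$, and for adjacent vertices
these edges are opposite sides of a square. So $h=h'$, a contradiction.

Suppose instead that the types contain $i$. If $x,x'$ are the outer endpoints
of the two edges, then $\psi(x')=\psi(x)[h][h']u$ with
$u\in\langle G_{i-1},G_{i+1}\rangle$. As the image edges are dual to the same
hyperplane, $[h][h']\in G_i\cap\langle G_{i-1},G_{i+1}\rangle=1$. This
contradicts the choice of $\Delta'$. \qed

\noindent{\bf Proof of theorem \ref{arith}} \hspace{2mm} By
\cite[III.H.1.13]{BH}, a $t$-local geodesic in $B$ is a
$(2,2\delta)$-quasigeodesic. The vertices $1$ and $g$ of $B$ are at distance
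at most $2|g|$. Lemmas \ref{rep} and \ref{local} therefore give an action of
$\Delta$ on $\Hy$, preserving $\Lambda$, with
$$d(o,\gamma o)\geqslant\frac{\epsilon}{8}\,d(x_0,\gamma x_0)
-\epsilon\Bigl(\frac\delta2+1\Bigr).$$
The orbit map is thus a quasi-isometric embedding, and the action is faithful
because $\Delta$ is torsion-free. Each $\gamma\ne1$ acts freely on
$\widetilde X$ and preserves types, so no power of it inverts a hyperplane.
By \cite{Ha} it translates a combinatorial axis, necessarily by at least
$\sys(X)$. Applying the inequality to its powers shows that its translation
length in $\Hy$ is at least $\epsilon\sys(X)/8\geqslant\sys(X)/20$.

Add one more unit vector, on which $\Delta$ acts by the determinant, to make
the action orientation preserving. Call the resulting space $W$. By the
Hasse--Minkowski theorem, every admissible space over $K$ of dimension at
least $\dim W+3$ has the form $W\perp W'$. Let $\Delta$ act trivially on
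$W'$. It then preserves an $\cal O$-lattice in $W\perp W'$, whose stabilizer
is the required group. \qed

\section{Closed manifolds}\label{closed}

Here we prove proposition \ref{cover}. Separating conjugacy classes from a
subgroup by means of a virtual retraction is a known technique; compare
\cite{CZ}. Bars denote closures in $\widehat\Gamma_0$.

There are finitely many conjugacy classes of elements $g\ne1$ in $\Gamma_0$
with translation length at most $2R$, and none of them meets $\Delta$. We
claim that no such $g$ is conjugate into $\overline\Delta$ in
$\widehat\Gamma_0$. Granting this, compactness gives a finite index normal
subgroup $N\subset\Gamma_0$ such that $\Delta N$ misses all these classes,
and $\Delta N$ is the desired subgroup.

The finite index subgroups of $\Delta$ are quasiconvex, hence separable, so
$\overline\Delta\cong\widehat\Delta$. As $\Delta$ is torsion-free and
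discrete, it has finite cohomological dimension, and $\widehat\Delta$ is
torsion-free by theorem \ref{profinite}. This proves the claim when $g$ has
finite order.

Suppose then that $g$ has infinite order and $x^{-1}gx\in\overline\Delta$.
Let $\Gamma_s$ be a special subgroup of finite index, and
$\Delta_1=\Delta\cap\Gamma_s$. There is a retraction
$\tau\colon\Gamma_1\to\Delta_1$ from a finite index subgroup
$\Gamma_1\subset\Gamma_s$, and it extends to the closures. Replacing $g$ by a
conjugate, we may assume that $x\in\overline\Gamma_1$. Let $h\ne 1$ be a
power of $g$ lying in $\Gamma_1$. Then
$x^{-1}hx\in\overline\Delta\cap\overline\Gamma_s=\overline\Delta_1$, so
$$x^{-1}hx=\tau(x)^{-1}\tau(h)\tau(x).$$
By theorem \ref{profinite}, $h$ is conjugate to $\tau(h)$ in $\Gamma_1$.
After conjugating $g$ once more, and changing $x$ accordingly, we may assume
that $h=\tau(h)$. Now $z=x\tau(x)^{-1}$ commutes with $h$, and
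$z^{-1}gz\in\overline\Delta$. The subgroup $\langle h\rangle$ has finite
index in the centralizer of $h$ in $\Gamma_1$, so by theorem \ref{profinite}
again, $z\in\overline{\langle h\rangle}\,c$ for some $c\in\Gamma_1$. As $g$
commutes with $h$, we obtain
$c^{-1}gc=z^{-1}gz\in\overline\Delta\cap\Gamma_0=\Delta$, a contradiction.
\qed

\section{A random complex}\label{random}

The rest of the paper is devoted to theorem \ref{complex}. We may assume that
$L\geqslant2$ is an integer. Put $\ell=3L$ and $m_0=10(4\ell+1)$, fix a
multiple $m\geqslant4m_0$ of $6$, and let $k=m+1$. The construction depends
on a large integer $d$. All asymptotic notation refers to $d\to\infty$, and
is uniform in everything except $L$, $D$ and $m$.

\subsection{A layered graph}

Choose a prime $q$ between $d^{4\ell+1}$ and $2d^{4\ell+1}$, and let
$V=PGL_2({\mathbb F}_q)$ and $v=|V|\leqsl q^3$. Given $a_1,\ldots,a_d\in V$,
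let $A$ be the $V\times V$ matrix with $A(u,u')=\#\{i:ua_i=u'\}/d$. Let $J$
be the matrix with all entries $1/v$.

\begin{lemma}
The $a_i$ can be chosen to satisfy no reduced relation of length at most
$4\ell$, and so that $A-J$ has operator norm at most $\lambda:=d^{-1/3}$.
\end{lemma}

\pf Choose them independently and uniformly. There are $O(d^{4\ell})$ words
to consider, and each vanishes with probability $O(1/q)$ \cite{GHSSV}. By the
matrix Bernstein inequality \cite{Tr}, the second condition fails with
probability at most $2v\exp(-d^{1/3}/3)$. \qed

Let $\Theta$ be the graph whose vertex set consists of copies
$V_0,\ldots,V_m$ of $V$, with an edge directed from $u\in V_{j-1}$ to
$ua_i\in V_j$ for all $u,i,j$. The $vd$ edges from $V_{j-1}$ to $V_j$ form
the {\it layer} $E_j$. This graph is connected and has girth greater than
$4\ell$. Since $\lambda^{m_0}=o(1/v)$, a product of at least $m_0$ matrices,
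each equal to $A$ or its transpose, has all its entries equal to
$(1+o(1))/v$.

A {\it circuit} is an ordered pair $(w,w')$ of directed paths from $V_0$ to
$V_m$ with the same endpoints. We regard it also as a closed walk with $2m$
{\it positions} for edges. There are $N=(1+o(1))d^{2m}$ circuits, and the
estimate on products has the following consequence.

\bigskip\noindent $(*)$ For a uniformly random circuit, the walk occupying
any given $2m-m_0$ or fewer consecutive positions is uniformly distributed,
up to a factor $1+o(1)$, among the walks through the corresponding layers.
\bigskip

A circuit is {\it good} if it does not backtrack, and any two of its vertices
which are more than $2\ell$ apart along it are at least $\ell$ apart in
$\Theta$. A good circuit is embedded.

\begin{lemma}\label{good}
Of the circuits having a given edge $e$ in a given position, a proportion
$O(1/d)$ fail to be good.
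\end{lemma}

\pf Backtracking can occur only at the two ends, and has probability $O(1/d)$
by $(*)$. Consider then a circuit without backtracking which is divided into
arcs $\alpha,\alpha'$, with $2\ell<|\alpha|\leqslant|\alpha'|$, by the ends
of a path $\beta$ of length less than $\ell$. From the abstract graph
$\alpha\cup\alpha'\cup\beta$ remove a subarc of $\alpha$ of length $\ell$ and
a subarc of $\alpha'$ of length $m_0$, both avoiding $e$. What remains is a
tree with at most $2m-m_0-2$ edges other than $e$. Once this tree is mapped
to $\Theta$, the first subarc is determined, by the girth, and there are
$O(d^{m_0}/v)$ choices for the second. So there are $O(d^{2m-2}/v)$ such
circuits, out of $(1+o(1))d^{2m-1}/v$. \qed

A {\it short loop} is a non-trivial closed walk without backtracking made up
of at most $L$ pieces. Each piece is either a single edge or an arc of length
at most $m$ in a good circuit, and different arcs must belong to different
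circuits. A {\it conflict} is either the set of circuits used in a short
loop, or a pair of good circuits with two consecutive edges in common. Put
$\rho=d^{3/2}v/N$.

\begin{lemma}\label{conflict}
For every good circuit $c$, the sum of $\rho^{|C|}$ over all conflicts $C$
containing $c$ is $o(\rho)$.
\end{lemma}

\pf By $(*)$, $\rho$ times the number of circuits containing a given path of
length $a\leqslant m$ is $O(d^{3/2-a})$. Taking $a=2$ disposes of the
conflicts of the second kind.

Write a short loop using $c$ as $\alpha\beta$, where $\alpha$ is the arc in
$c$. The length $j$ of $\beta$ is at least $\ell$, for otherwise
$|\alpha|>3\ell$ and $c$ would not be good. There are $O(1)$ choices for
$\alpha$, for $j$ and for the subdivision of $\beta$ into pieces. Given
these, there are $O(d^{j-\ell})$ choices for $\beta$, since its last $\ell$
steps are determined. The sum of $\rho^{|C|-1}$ over these conflicts is
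therefore $O(d^{j-\ell}d^{3L/2-j})=o(1)$. \qed

\subsection{Choosing the faces}

A {\it system} assigns to each edge $e$ of $\Theta$ a bijection $h_e$ of a
set $\Omega$. We consider {\it real} systems, where $\Omega=\R$ and the $h_e$
are increasing, and {\it finite} systems, where $\Omega=\{1,\ldots,D'\}$ for
some $D'\leqslant D$. For a directed path $w$, let $h_w$ be the composite of
the $h_e$ along $w$. A circuit $(w,w')$ is {\it flat} if $h_w=h_{w'}$.

A {\it potential} $p$ assigns a point $p_u\in\Omega$ to each vertex $u$. An
edge $e$ from $u$ to $u'$ {\it offers} the value $h_e(p_u)$ to $u'$ and the
value $h_e^{-1}(p_{u'})$ to $u$. It is {\it tight} if $h_e(p_u)=p_{u'}$, and
otherwise {\it slack}. In a real system a slack edge is {\it rising} or
{\it falling} according as $h_e(p_u)>p_{u'}$ or $h_e(p_u)<p_{u'}$. We say
that $p$ {\it refutes} a circuit $(w,w')$ in each of the following cases. \\
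\indent (a) Exactly one position is occupied by a slack edge. \\
\indent (b) Exactly two positions are, they are consecutive, and the two
edges offer different values to the vertex between them. \\
\indent (c) The system is real, some edge of the circuit is slack, $w$ has no
falling edge and $w'$ has no rising edge. \\
A refuted circuit is not flat. In case (c), for instance, if the endpoints
are $x$ and $z$, then $h_w(p_x)\geqslant p_z\geqslant h_{w'}(p_x)$ and one of
the inequalities is strict.

\begin{prop}\label{choice}
For large $d$ there is a set $\cal F$ of good circuits, containing no
conflict, with the following properties. Consider any system for which all
members of $\cal F$ are flat. \\
$(1)$ A potential with $s\geqslant1$ slack edges refutes a proportion
$o(s/vd)$ of all circuits. \\
$(2)$ If the system is finite, a proportion $1-o(1)$ of all circuits are
flat.
\end{prop}

\pf Put each good circuit in $\cal F$ independently with probability $\rho$.
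We call a set $F$ of good circuits a {\it target} in two cases. The first is
that $F$ consists of the good circuits refuted by some potential with
$s\geqslant1$ slack edges, for some system, and
$|F|\geqslant d^{-1/4}sN/vd$. The second is that $F$ consists of the non-flat
good circuits of some finite system, and $|F|\geqslant d^{-1/4}N$. A refuted
circuit contains a slack edge. So by lemma \ref{good} and $(*)$, it suffices
that $\cal F$ meet every target and contain no conflict.

The set of refuted circuits is determined by knowing which edges are slack,
which are rising, and which of the $2s$ offers of slack edges coincide. Hence
there are $\exp(O(s\log d))$ targets of the first kind for each $s$, and they
have $\rho|F|\geqslant d^{1/4}s$. There are $\exp(O(vd))$ targets of the
second kind, and they have $\rho|F|\geqslant d^{1/4}vd$. Setting
$y_F=\exp(-\rho|F|/2)$, we get $\sum_Fy_F=o(1)$.

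We use the Lov\'asz local lemma \cite{AS}: finitely many events can be
simultaneously avoided if they have weights $y\in[0,1)$ such that each has
probability at most $y\prod(1-y')$, the product being over the other events
with which it shares a variable. Give the event ${\cal F}\cap F=\emptyset$
the weight $y_F$, and for each conflict $C$ give the event
$C\subset{\cal F}$ the weight $2\rho^{|C|}$. By lemma \ref{conflict}, the
product is $1-o(1)$ for a conflict and at least $\frac12\exp(-o(\rho)|F|)$
for a target. The probabilities of the events are $\rho^{|C|}$ and at most
$y_F^2$ respectively, so the hypothesis holds. \qed

Give the edges of $E_j$ the type $j$. For each $(w,w')\in{\cal F}$, add to
$\Theta$ a new edge of type $0$ joining the endpoints, and two $k$-gons, one
bounded by this edge and $w$, the other by this edge and $w'$. Call the
result $X$. Topologically it is $\Theta$ with a disc attached along each
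member of $\cal F$. The absence of conflicts of the second kind means that
$X$ is a $k$-gonal complex.

\begin{lemma}\label{systole}
The group $\pi_1(X)$ is infinite, and $\sys(X)>L$.
\end{lemma}

\pf Distinct edges of the same type make an angle of at least $\pi$ at a
common vertex. So a cycle in $E_1$ is a closed geodesic, and has infinite
order.

A closed edge path of length at most $L$ in the square subdivision can be
homotoped to a loop in $\Theta$ made up of at most $L$ pieces, each lying in
a single edge or in a member of $\cal F$. Suppose some such loop is
essential. Choose one with the fewest pieces and, subject to this, the least
length. It does not backtrack, and its arcs have length at most $m$. No
member of $\cal F$ is used twice, since cutting across its disc would give
two loops with fewer pieces, one of them essential. So it is a short loop.
Since the girth exceeds $L$ it uses at least one circuit, and $\cal F$
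contains a conflict, which is absurd. \qed

\section{Actions on the line}\label{actions}

To finish the proof of theorem \ref{complex} we show that, for large $d$,
every action of $\pi_1(X)$ on $\R$ by increasing homeomorphisms, or on a set
of at most $D$ points, has a global fixed point.

Suppose we have an action without one. A spanning tree of $\Theta$ associates
a generator of $\pi_1(X)$ to each edge. We obtain a system for which all
members of $\cal F$ are flat, and {\it every potential has a slack edge}. In
the real case, $\max_eh_e^{\pm1}$ is a homeomorphism without fixed points.
Conjugating it to translation by $1$, we may assume that each $h_e$ moves
points by at most $1$.

Call a layer {\it almost tight} if $o(vd)$ of its edges are slack, and a path
{\it tight} if all its edges are. For $1\leqslant j<m$ consider the
statement:

\bigskip\noindent $(H_j)$ For some potential the layers $E_{j+1},\ldots,E_m$
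are almost tight, and the proportion of tight paths among the directed paths
from $V_0$ to $V_j$ is bounded away from zero.
\bigskip

We first prove $(H_{m-1})$; only here is the order on $\R$ used. We then make
all the layers almost tight, and finally remove the remaining slack edges.
For matrices, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ denote the
Hilbert--Schmidt inner product and norm.

\subsection{A balanced potential}

\begin{lemma}\label{real}
$(H_{m-1})$ holds if the system is real.
\end{lemma}

\pf Given numbers $\sigma_e\in[-1,1]$, let $S_j$ be the matrix whose
$(u,u')$ entry is $\sigma_e/d$ if $e\in E_j$ runs from $u$ to $u'$, and is
zero if there is no such edge. Put
$$P_\pm=(A\pm S_1)\cdots(A\pm S_m),\qquad b=(P_+-P_-){\bf 1}\in\R^{V_0},$$
where $\bf 1$ is the vector of ones. Note that $|b_x|\leqslant2^m$. We claim
that $\sigma$ and a potential $p$ can be chosen so that \\
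\indent (i) $\sigma_e=1$ on rising edges and $\sigma_e=-1$ on falling edges;
\\
\indent (ii) the $\sigma_e$ sum to zero over the edges entering any vertex
outside $V_0$; \\
\indent (iii) $p_x=-d\,b_x$ for $x\in V_0$. \\
To see this, restrict $p_u$ to the interval $I_j=[-2^md-2j,2^md+2j]$ for
$u\in V_j$. To $(\sigma,p)$ associate the set of $(\sigma',p')$ such that
$\sigma'$ satisfies (i) with respect to $p$, $p'=-d\,b(\sigma)$ on $V_0$, and
each other $p'_u$ maximizes $p'_u\sum\sigma_e$ on its interval, the sum being
over the edges entering $u$. This correspondence has closed graph and
non-empty convex values, so it has a fixed point by Kakutani's theorem. There
(i) and (iii) hold. If the sum at $u\in V_j$ were positive, $p_u$ would be
the top of $I_j$, so that all edges entering $u$ would be falling and the sum
would be negative. The opposite sign is excluded in the same way, giving
(ii).

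By (ii), column $z$ of $P_\pm$ is the distribution of the endpoint of a walk
which runs backwards from $z\in V_m$, using an edge $e$ entering its current
vertex with probability $(1\pm\sigma_e)/d$. The $+$ walk uses no falling
edge, so the potential decreases by at most $1$ at each step. Along the $-$
walk it increases by at most $1$. Hence $\sum_xb_xp_x\geqslant-2mv$, and
(iii) gives
$$\|(P_+-P_-)J\|_2^2=\frac1v\sum_xb_x^2\leqslant\frac{2m}{d}.$$

Next expand $P_+-P_-$ as a sum of products of $m$ factors. Since $m$ is even,
the term $S_1\cdots S_m$ cancels, and each remaining product has a factor
$A$. Multiply on the right by $I-J$. Because $JS_j=0$ by (ii), and
$J(I-J)=0$, the last factor $A$ in each product may be replaced by $A-J$,
which has operator norm at most $\lambda$. All the factors have operator norm
at most $1$. On one side of $A-J$ there are at least $m_0$ of them, each
dominated entrywise by $A$, and their product has Hilbert--Schmidt norm at
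most $2$. Thus $\|(P_+-P_-)(I-J)\|_2=O(\lambda)$, and altogether
\begin{equation}\label{close}
\|P_+-P_-\|_2=o(1).
\end{equation}

Each entry of $P_+$ is a sum over directed paths. Let $P'_+$ be the
contribution of those which are not tight. Then $\langle P'_+,P_-\rangle$ is
a sum over circuits, with weights at most $4^md^{-2m}$, in which only
circuits refuted by (c) have non-zero weight. It is therefore $o(1)$ by
proposition \ref{choice}. Using (\ref{close}),
$$\|P'_+\|_2^2\leqslant\langle P'_+,P_+\rangle
=\langle P'_+,P_-\rangle+o(1)=o(1).$$
So the $+$ walk from a uniformly random $z$ is tight with probability
$1-o(1)$, and by symmetry so is the $-$ walk. Their first steps show that
$E_m$ has $o(vd)$ rising and $o(vd)$ falling edges. As no path has
probability more than $2^m/vd^m$, a proportion at least $2^{-m}-o(1)$ of all
the paths are tight. \qed

\begin{lemma}\label{finite}
$(H_{m-1})$ holds if the system is finite.
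\end{lemma}

\pf By proposition \ref{choice}(2) there is $x\in V_0$ such that almost all
circuits through $x$ are flat. Fix $\omega\in\Omega$. For $z\in V_m$, let
$p_z$ be the commonest value of $h_w(\omega)$ among the directed paths $w$
from $x$ to $z$. A random directed path from $x$ to $V_m$ consists of a path
$w_0$ ending at some $u\in V_{m-1}$, followed by an edge $e$. With
probability $1-o(1)$, the edge $e$ offers $h_{w_0}(\omega)$ to $u$. Now $u$
is asymptotically uniform, and $w_0$ and $e$ are independent given $u$. Hence
$E_m$ is almost tight if $p_u$ is the value most often offered to $u$ by its
outgoing edges. Choose the rest of $p$ at random. Then each path from $V_0$
to $V_{m-1}$ is tight with probability at least $D^{-m}$, so some choice has
the required proportion of tight paths. \qed

\subsection{Making most edges tight}

\begin{lemma}\label{most}
There is a potential for which every layer is almost tight.
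\end{lemma}

\pf We first show that $(H_j)$ implies $(H_{j-1})$ for $2\leqslant j<m$. Let
$p$ be as in $(H_j)$. For $x\in V_0$, let $a(x)$ be the proportion of the
directed paths from $x$ to $V_j$ which are tight, so that
$\E\,a\geqslant\kappa$ for some constant $\kappa>0$. Call a directed path
from $V_0$ {\it broken} if its first $j-2$ edges are tight and the next two
offer different values to the vertex between them. Let $f(x)$ be the
proportion of the paths from $x$ which are broken.

Suppose that $w$ is broken, the first $j$ edges of $w'$ are tight, and all
later edges of both are tight. Then $(w,w')$ is refuted by (a) or (b). By
$(H_j)$ and $(*)$, the last of these three conditions excludes only $o(N)$
circuits, so only $o(N)$ circuits satisfy the first two. Their number is
$d^{2m}\langle UA,U'A\rangle$, where $U$ and $U'$ are the contributions to
$A^{m-1}$ of the paths satisfying the first and the second condition
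respectively. Since $\|U\|_2,\|U'\|_2\leqslant2$,
$$\E[f(x)a(x)]=\langle UJ,U'J\rangle=\langle UA,U'A\rangle+O(\lambda)=o(1).$$

Take a uniformly random directed path, starting at $x\in V_0$. Let $e$ be its
edge in $E_{j-1}$, running from $y$ to $u$. Let $\phi(y)\in[0,1]$ be the
conditional expectation, given $y$, of $a(x)$ times the indicator that the
path is tight as far as $y$. Let $\mu_u$ be the distribution of the values
offered to $u$ by its outgoing edges. The last display says that
\begin{equation}\label{agree}
\E\bigl[\phi(y)\bigl(1-\mu_u(h_e(p_y))\bigr)\bigr]=o(1).
\end{equation}
Redefine $p_u$, for each $u\in V_{j-1}$, to be a value of greatest
$\mu_u$-mass. This does not change $\phi$ or the offers to $u$. We have
$\E\,\phi\geqslant\E\,a^2\geqslant\kappa^2$. Since $\|A-J\|\leqslant\lambda$,
the mean of $\phi(y)$ given $u$ is at least $\kappa^2/2$ for all but $o(v)$
vertices $u$. So (\ref{agree}) shows that $E_j$ is now almost tight. If $e$
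is now slack, then $\mu_u(h_e(p_y))\leqslant\frac12$, so such edges
contribute $o(1)$ to $\E\,\phi(y)$. A proportion at least $\kappa^2-o(1)$ of
the paths to $V_{j-1}$ are therefore tight. This proves $(H_{j-1})$.

We thus have $(H_1)$. A circuit whose edges outside $E_1$ are tight is
refuted unless its two edges in $E_1$ offer the same value to their common
vertex. By $(*)$, two random edges leaving a random $x\in V_0$ offer it the
same value with probability $1-o(1)$. Redefining $p_x$ to be the commonest
offer makes $E_1$ almost tight as well. \qed

\subsection{Making all edges tight}

The last step uses local minimality in the manner of Kaufman, Kazhdan and
Lubotzky \cite{KKL}. Choose a potential with the least possible number $s$ of
slack edges, and put $\beta=s/vd$. We know that $\beta>0$, and $\beta=o(1)$
by lemma \ref{most}. For a random circuit, let $Z$ be the number of positions
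occupied by slack edges, so that $\E\,Z=(2+o(1))\beta$. Let $T$ be the
expected number of pairs of consecutive positions whose edges are both slack
and offer the same value to the vertex between them. We estimate $T$ in two
ways.

Fix two positions which are not consecutive. By $(*)$, the probability that
both are slack is $(1+o(1))\,f^TPf'/v$. Here $P$ is a non-empty product of
copies of $A$ and its transpose, and $f,f'\colon V\to[0,1]$ record the
proportion of slack edges of the relevant layer at each vertex. These
functions have mean at most $\beta$, so the probability is
$O(\beta^2+\lambda\beta)=o(\beta)$. The refuted circuits also have
probability $o(\beta)$. Any other circuit with $Z>0$ has $Z=2$ and is counted
by $T$. As $Z\leqslant2m$, it follows that
\begin{equation}\label{lower}
T\geqslant\beta-o(\beta).
\end{equation}

For a vertex $u$, let $\mu$ and $\mu'$ be the distributions of the values
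offered by its incoming and its outgoing edges. If $u\in V_0\cup V_m$, let
both be the distribution for all the edges at $u$. Put
$\nu=\mu+\mu'$, $r(u)=2-\nu(p_u)$ and $y(u)=\min(1,r(u))$. Changing $p_u$
cannot increase the number of tight edges, so
$\nu(\omega)\leqslant\nu(p_u)$ for all $\omega$. Hence
$\nu(\omega)\leqslant y(u)$ when $\omega\ne p_u$, and
$$\sum_{\omega\ne p_u}\mu(\omega)\mu'(\omega)
\leqslant\frac14\sum_{\omega\ne p_u}\nu(\omega)^2
\leqslant\frac14\,y(u)r(u).$$
Average over $u$, sum over the $2m$ corners of a circuit, and collect the
terms belonging to each edge. By $(*)$ we obtain
$$T\leqslant\frac{1+o(1)}{2vd}\sum_{e\ {\rm slack}}\bigl(y(u)+y(u')\bigr)
\leqslant\frac{1+o(1)}{2vd}\Bigl(s+\sum_ey(u)y(u')\Bigr),$$
where $u,u'$ are the ends of $e$. On each $V_j$ the function $y$ has mean at
most $2\beta$, so the last sum is $O(\beta^2+\lambda\beta)vd$. Thus
$T\leqslant\beta/2+o(\beta)$, contradicting (\ref{lower}) for large $d$.

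We conclude that the actions in question all have global fixed points. By
\S\ref{background}, $\pi_1(X)$ has no non-trivial homomorphism to
$Homeo_+(\R)$. Applied to actions on cosets, the conclusion shows that it has
no proper subgroup of index at most $D$. Together with lemma \ref{systole},
this proves theorem \ref{complex}. \qed

\end{document}
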